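\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\B}{{\rm B}}
\newcommand{\U}{{\rm U}}
\newcommand{\Sr}{{\rm S}}
\newcommand{\Z}{{\rm Z}}
\newcommand{\gr}{{\rm gr}\,}
\newcommand{\ot}{\otimes}
\newcommand{\g}{\mathfrak g}
\newcommand{\ag}{\mathfrak a}
\newcommand{\kg}{\mathfrak k}
\newcommand{\pg}{\mathfrak p}
\newcommand{\h}{\mathfrak h}
\newcommand{\tg}{\mathfrak t}
\newcommand{\n}{\mathfrak n}
\newcommand{\lv}{\mathfrak l}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
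\newcommand{\m}{\mathfrak m}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\oa}{\mathfrak o}
\newcommand{\spa}{\mathfrak{sp}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\dn}{\mathbin{\downarrow}}
\newcommand{\hf}{\tfrac12}

\begin{document}

\title{\Large\bf On the representations of twisted Yangians\\
for arbitrary symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the finite-dimensional irreducible representations of the twisted
Yangians associated with the symmetric pairs $(\g,\kg)$. They are described by
Drinfeld polynomials and at most one further parameter. When $\kg$ is semisimple,
this parameter is tied to the zeros of the polynomials by one explicit condition.
The result completes the classification in types $B$, $C$ and $D$ and covers all
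exceptional pairs. The classification theorem for the Yangian $\Y(\ag)$ is the
case of the pair $(\ag\oplus\ag,\ag)$.
\end{abstract}

\section{Introduction}

By a theorem of Drinfeld~\cite{d}, which rests on the work of Tarasov~\cite{t},
the finite-dimensional irreducible representations of the Yangian $\Y(\ag)$ of a
simple Lie algebra $\ag$ are labelled by tuples of monic polynomials. For $\ag$ of
type $B$, $C$ or $D$, Arnaudon, Molev and Ragoucy~\cite[Theorem~5.16]{amr} obtained
the classification directly in the $R$-matrix presentation. The presentations
have since been identified \cite{grw0,jlm}, and the theorem has been extended
to the orthosymplectic Lie superalgebras, the last cases being settled by Huang
and Lu~\cite{hl}.

The Yangian belongs to a larger family of algebras, attached to symmetric pairs.
An involution $\theta$ of a semisimple Lie algebra $\g$, with fixed point
subalgebra $\kg$, gives rise to {\it twisted Yangians\/}. These are coideal
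subalgebras of $\Y(\g)$ deforming the twisted current algebra, and the pair
$(\ag\oplus\ag,\ag)$ gives back $\Y(\ag)$. They were constructed in type $A$ by
Olshanski~\cite{o} and by Molev and Ragoucy~\cite{mr}, and in types $B$, $C$, $D$,
inside the Yangians of \cite{amr}, by Guay and Regelskis~\cite{gr}. For general
pairs see MacKay~\cite{mac}, Belliard and Regelskis~\cite{br} and Lu~\cite{lu}.

The finite-dimensional irreducible representations are known in type $A$
\cite{m98,mr}. In types $B$, $C$, $D$, Guay, Regelskis and
Wendlandt~\cite{grw1,grw2} classified them for the trivial involution and for
the pairs $(\spa_{2n},\gl_n)$, $(\oa_{2n},\gl_n)$,
$(\oa_N,\oa_{N-2}\oplus\oa_2)$ and $(\oa_{2n+1},\oa_{2n})$; see also \cite{w}.
For the other pairs $(\oa_{p+q},\oa_p\oplus\oa_q)$ and
$(\spa_{p+q},\spa_p\oplus\spa_q)$, the paper \cite{grw2} gives necessary conditions
and points out that they are not sufficient; the case where $p$ and $q$ are both
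odd is left aside there. A solution in the symplectic case was announced in
\cite{grw2}. We know of no published proof of it, and of no classification for the
remaining orthogonal pairs or for the exceptional pairs.

In this paper we solve the problem for all these pairs; see Theorem~\ref{thm:main}.
The highest weight of a finite-dimensional irreducible representation is encoded by
polynomials $P_1(u),\dots,P_n(u)$ and, if the Vogan diagram of $\theta$ has a
noncompact node, by a number $c$. If there is no such node, or if $\kg$ has a
center, then all such data occur. Otherwise one more condition is needed. Starting
from $c$, one moves along the Dynkin diagram and descends through strings of zeros
of the polynomials, and the condition says that the descent gets far enough. It
takes one of five explicit forms. The only pair outside the scope of our argument
is $(\sll_{2n+1},\oa_{2n+1})$, for which the answer is due to Molev~\cite{m98}.

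The proof uses no defining relations of the twisted Yangians. We first show that
the coideal property forces their Levi reductions of rank one to be Olshanski's
algebras or $\Y(\sll_2)$, up to central elements. The first step here,
Lemma~\ref{lem:rigid}, adapts an argument of Lu~\cite{lu} to reductive Lie algebras.
Next we introduce reflections of highest weights at noncompact nodes. They are
modelled on the odd reflections for super Yangians \cite{lu22,m22,mr24}; a
precursor is the involution used in \cite{grw2} for the pair
$(\oa_{2n+1},\oa_{2n})$. Finally, as in the proof of Huang and Lu~\cite{hl} for
superalgebras, we use reflections to reach the one missing simple root, here a
root of $\kg$, and deduce finite-dimensionality from the nilpotency of root
vectors. Thus no fundamental representations have to be constructed.

\section{Definitions and preliminaries}\label{sec:def}

Let $\g$ be a complex semisimple Lie algebra with an automorphism $\theta$ such
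that $\theta^2=1$. We suppose that either $\g$ is simple, or $\g=\ag\oplus\ag$ with
$\ag$ simple and $\theta$ swaps the summands. Write $\g=\kg\oplus\pg$ for the
eigenspace decomposition. Fix a positive multiple $(\ ,\,)$ of the Killing form and
a $\theta$-stable triangular decomposition $\g=\n_-\oplus\h\oplus\n_+$. Then
$\tg=\h\cap\kg$ is a Cartan subalgebra of $\kg$. We identify $\h$ with $\h^*$ and
write $\bar\al$ for the projection of $\al\in\h$ to $\tg$. Let $\al_1,\dots,\al_n$
be the simple roots, put $d_j=(\al_j,\al_j)/2$ and define $j^*$ by
$\theta\al_j=\al_{j^*}$.

A root is {\it complex\/} if $\theta$ moves it. Otherwise it is {\it compact\/} or
{\it noncompact\/} according to whether its root space lies in $\kg$ or in $\pg$.
The same terms apply to the nodes $j$; see \cite[Chapter~VI]{k}. The positive roots
of $\kg$ are the $\bar\al$ with $\al$ positive and compact or complex. If the
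node $j$ is compact or complex, then $\bar\al_j$ is a simple root of $\kg$. Let $\rho$
and $\rho_\kg$ be the half-sums of the positive roots of $\g$ and $\kg$. We assume
that $(\al_j,\al_{j^*})=0$ for complex $j$. This excludes only the pair
$(\sll_{2n+1},\oa_{2n+1})$; see Remark~\ref{rem:odd}.

We shall use the following series in $u^{-1}$, where $P$ is a monic polynomial:
\[
\be_c(u)=\frac{u-c}{u+c},\qquad D_d(P)=\frac{P(u+d/2)}{P(u-d/2)}.
\]
The map $D_d$ is multiplicative and injective, and
\begin{equation}\label{step}
\be_{-c}=\be_c^{-1},\qquad D_d(u^2-c^2)=\be_{c-d/2}\,\be_{c+d/2}^{-1}.
\end{equation}
The coefficients of $u^{-1}$ in $\be_c$ and $D_d(P)$ are $-2c$ and $d\deg P$.

Let $\Y=\Y(\g)$ be the Yangian with Drinfeld's generators
$e_{j,r},f_{j,r},h_{j,r}$, $r\geqslant0$, and set
$h_j(u)=1+\sum_r h_{j,r}u^{-r-1}$. We need the following standard facts; see
\cite[Chapter~12]{cp} and \cite{d,gnw,grw0,lev}.

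\medskip\noindent{\bf (Y1)}
Giving the generators degree $r$ defines a filtration $F_0\subset F_1\subset\cdots$
with $F_0=\U(\g)$ and $\gr\Y=\U(\g[x])$. We call the image of an element in
$\gr\Y$ its {\it symbol}, and the element a {\it lift\/} of its symbol. There is a
triangular decomposition $\Y=\Y^-\ot\Y^0\ot\Y^+$, where $\Y^0$ is the polynomial
algebra in the $h_{j,r}$.

\medskip\noindent{\bf (Y2)}
If $\partial$ denotes the operator $e_{i,r}\mapsto e_{i,r+1}$, then
\[
h_j(u)\,e_{i,r}\,h_j(u)^{-1}=
\frac{u-\partial+(\al_i,\al_j)/2}{u-\partial-(\al_i,\al_j)/2}\;e_{i,r}.
\]
The same holds for $f_{i,r}$ with the fraction inverted.

\medskip\noindent{\bf (Y3)}
The algebra $\Y$ is generated by $\g$ and lifts $J(y)$ of $yx$, which depend
linearly and equivariantly on $y\in\g$. The coproduct is filtered, the elements of
$\g$ are primitive, and
\[
\Delta J(y)=J(y)\ot1+1\ot J(y)+\hf\,[y\ot1,\Omega_\g],
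\]
where $\Omega_\g$ is the Casimir tensor. Automorphisms of $\g$ extend to filtered
Hopf algebra automorphisms of $\Y$. The shifts $\tau_s:J(y)\mapsto J(y)+sy$ are
also Hopf algebra automorphisms, and $\tau_sh_j(u)=h_j(u-s)$. For $b\in F_r$ we have
$\tau_sb-b\in F_{r-1}$, and the image of this element in degree $r-1$ is obtained
by applying $s\,d/dx$ to the symbol of $b$. The map $\sigma:y\mapsto y$,
$J(y)\mapsto-J(y)$ is an algebra automorphism which reverses the coproduct.

\medskip\noindent{\bf (Y4)}
The algebra $\Y$ is also generated by $\g$ and the $h_{j,1}$. With root vectors
normalized by $(e_\al,f_\al)=1$,
\[
\Delta h_{j,1}=h_{j,1}\ot1+1\ot h_{j,1}+h_{j,0}\ot h_{j,0}
-\sum_{\al>0}(\al,\al_j)\,f_\al\ot e_\al.
\]
Moreover, $\Delta h_j(u)=h_j(u)\ot h_j(u)$ modulo tensors whose second factor has
positive weight.

\medskip\noindent{\bf (Y5)}
Let $L(\la)$ be the irreducible highest weight module in which $h_j(u)$ acts on the
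highest vector by $\la_j(u)\in1+u^{-1}\CC[[u^{-1}]]$. It is finite-dimensional if and
only if $\la_j=D_{d_j}(Q_j)$ for some monic polynomials $Q_j$ \cite{d}. If all
$\la_j$ are rational, then its weight spaces are finite-dimensional
\cite[Proposition~4.2]{bfm}.

\medskip
Extend $\theta$ to $\g[x]$ by $\theta(yx^r)=(-1)^r\theta(y)x^r$.

\begin{defin}
A {\it twisted Yangian\/} for $(\g,\kg)$ is a subalgebra $\B\subset\Y$ such that
$\Delta(\B)\subset\Y\ot\B$ and $\gr\B=\U(\g[x]^\theta)$ inside $\gr\Y$.
\end{defin}

The algebras $\Y(\g_N,\mathcal G)^{tw}$ of \cite{gr} satisfy this definition, as do
the special twisted Yangians and reflection algebras of type $A$ \cite{mbook,mr}.
Lu~\cite{lu} proves that twisted Yangians exist for every involution of a simple Lie
algebra. (He works with right coideals, which $\sigma$ turns into left ones.)
For $\g=\ag\oplus\ag$ an example is
\begin{equation}\label{diag}
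(1\ot\sigma)\,\Delta\big(\Y(\ag)\big)\subset\Y(\ag)\ot\Y(\ag),
\end{equation}
which is isomorphic to $\Y(\ag)$. From now on $\B$ is an arbitrary twisted Yangian.

\section{Reduction to low rank twisted Yangians}\label{sec:red}

\subsection{Levi projections}\label{subsec:levi}

Let $I$ be either the empty set or an orbit $\{i,i^*\}$. Write $\lv=\s\oplus\z$ for
the corresponding Levi subalgebra, where $\z$ is its center and $\s$ is zero,
$\sll_2$ or $\sll_2\oplus\sll_2$. Let $\Y_I$ be the subalgebra generated by $\Y^0$
and the $e_{i,r},f_{i,r}$ with $i\in I$. It contains $\Y(\s)$.

For $i\in I$ and $j\notin I$ put $m_{ij}=-(\al_i,\al_j)/d_i$, and let $T_{ij}$ be the
set of the $m_{ij}$ numbers
\[
(m_{ij}-1)\,d_i/2,\quad(m_{ij}-3)\,d_i/2,\quad\dots,\quad-(m_{ij}-1)\,d_i/2.
\]
Define series $g_i(u)$ and $z_j(u)$ with constant term $1$ (cf.~\cite{gklo}) by
\begin{equation}\label{gz}
h_i(u)^{-1}=g_i(u+d_i/2)\,g_i(u-d_i/2),\qquad
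h_j(u)=z_j(u)\prod_{i\in I}\prod_{t\in T_{ij}}g_i(u+t).
\end{equation}
By (Y2), conjugation by $g_i(u)$ acts on the $e_{i,r}$ as
$(u-\partial-d_i/2)/(u-\partial+d_i/2)$, and on the $f_{i,r}$ as the inverse fraction.
Hence the coefficients of the $z_j(u)$ are central in $\Y_I$. Their symbols form a
basis of $\z[x]$. So they generate a polynomial algebra $\Z_I$, and
\[
\Y_I=\Y(\s)\ot\Z_I,\qquad\gr\Y_I=\U(\lv[x]).
\]

Define $\varpi_I\in\tg$ by $(\varpi_I,\al_j)=0$ for $j\in I$ and $(\varpi_I,\al_j)=1$
otherwise. The eigenspaces $\Y^{[m]}$ of ${\rm ad}\,\varpi_I$ grade $\Y$, and they
grade $\B$ because $\tg\subset\B$. By the triangular decomposition, $\Y^{[0]}$ is the
direct sum of $\Y_I$ and the ideal $\sum_{m>0}\Y^{[-m]}\Y^{[m]}$. The projection
$\pi_I:\Y^{[0]}\to\Y_I$ is a filtered homomorphism which induces the similar
projection onto $\U(\lv[x])$. We extend it by zero to the other components, and we
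abbreviate $\pi_\varnothing$ to $\pi$.

The same construction for $\g\oplus\g$ shows that $(\pi_I\ot\pi_I)\Delta$ is
multiplicative on $\Y^{[0]}$ and vanishes on the kernel of $\pi_I$. It therefore
equals $\Delta_I\pi_I$ for a filtered homomorphism $\Delta_I:\Y_I\to\Y_I\ot\Y_I$. By
(Y4), $\Delta_I$ restricts to the usual coproduct of $\Y(\s)$, and
$\Delta_\varnothing h_j(u)=h_j(u)\ot h_j(u)$.

Put $\B_I=\pi_I(\B^{[0]})$. Then $\Delta_I(\B_I)\subset\Y_I\ot\B_I$. Choose a
homogeneous basis of $\g[x]^\theta$ consisting of $\tg$-weight vectors, and lift it to
weight vectors in $\B$. Ordered monomials in the lifts form a basis of $\B$. Order the
lifts so that those of negative, zero and positive $\varpi_I$-degree come in turn.
Then $\pi_I$ kills every monomial with a factor of positive degree, and it preserves
the symbols of the monomials in the lifts of $\lv[x]^\theta$. Consequently
\begin{equation}\label{grBI}
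\gr\B_I=\U(\lv[x]^\theta),\qquad
\B^{[0]}\cap\ker\pi_I=\sum_{m>0}\B^{[-m]}\B^{[m]}.
\end{equation}

For $y\in\pg$ set $\widehat J(y)=J(y)+\frac14[y,C_\kg]$, where $C_\kg$ is the Casimir
element of $\kg$. The invariance of $\Omega_\g$ gives the well-known formula
\cite{br,mac}
\begin{equation}\label{hatJ}
\Delta\widehat J(y)=\widehat J(y)\ot1+1\ot\widehat J(y)+[y\ot1,\Omega_\kg].
\end{equation}
We write $J_I(y)$ and $\widehat J_I(y)$ for the corresponding elements of $\Y(\s)$.

\begin{lem}\label{lem:rigid}
Let $(H,C,\m)$ be either $(\Y,\B,\g)$ or $(\Y_I,\B_I,\lv)$, and set
\[
N=\{b\in H\mid\Delta b-1\ot b\in H\ot C\},
\]
where $\Delta$ means $\Delta_I$ in the second case. Then
$\gr N\subset\gr C+\m[x]$. Moreover, for each $y\in[\m,\m]\cap\pg$ there is a unique
element $E(y)\in\m\cap\pg$ such that $\widehat J(y)+E(y)\in C$, with $\widehat J_I$ in
place of $\widehat J$ in the second case. The map $E$ commutes with the action of
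$\m\cap\kg$.
\end{lem}

\begin{proof}
Identify $\U(\m[x])$ with $\Sr(\m[x])$ as a coalgebra by symmetrization. If $\bar b$
is the symbol of an element of $N$, then all first partial derivatives of $\bar b$
lie in $\Sr(\m[x]^\theta)$. So the derivative with respect to a $\theta$-odd variable
is killed by all further derivatives, and is a constant. This proves the first claim.
In particular, $F_0N=F_0C\oplus(\m\cap\pg)$. By \eqref{hatJ} we have
$\widehat J(y)\in N$. Its difference with a lift of $yx$ in $C$ lies in $F_0N$, which
gives the existence and uniqueness of $E(y)$. Equivariance follows from uniqueness.
\end{proof}

The $\kg$-module $\pg$ is irreducible (or zero) if $\kg$ is semisimple. Otherwise it
is the sum of two irreducible modules, on which the one-dimensional center of $\kg$
acts by opposite nonzero characters. Thus there are $s\in\CC$ and a unique element
$\zeta$ of the center of $\kg$ such that
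\begin{equation}\label{gen}
\widehat J(y)+sy+\hf\,[y,\zeta]\in\B\qquad\text{for all }y\in\pg.
\end{equation}
We put $\eta=\rho_\kg+\zeta$ and note that
\begin{equation}\label{eta}
(\eta,\gamma)=(\gamma,\gamma)/2\qquad\text{for every simple root $\gamma$ of $\kg$}.
\end{equation}

\subsection{Low rank twisted Yangians}\label{subsec:low}

Consider $\sll_2$ with the positive root $\al$, where $(\al,\al)=2d$. After rescaling
$u$ by $d$, the algebra $\Y(\sll_2)$ is a quotient of $\Y(\gl_2)$. Let
$T(u)=[t_{ab}(u)]$, $a,b=\pm1$, be the generator matrix, so that $\pi$ takes
$t_{-1,-1}(u)\,t_{11}(u)^{-1}$ to $h(u)$. The entries $s_{ab}(u)$ of $T(u)\,T^t(-u)$,
for the orthogonal or symplectic transposition $t$, generate Olshanski's twisted
Yangians $\B^+$ and $\B^-$ for the pairs $(\sll_2,\oa_2)$ and $(\sll_2,\sll_2)$; see
\cite[Chapters~2 and~4]{mbook}. In both cases $\pi$ takes
$s_{11}(-u)\,s_{11}(u)^{-1}$ to
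\[
\psi(u)=h(u)/h(-u).
\]
The algebra $\B^+$ is stable under the lifts of the Weyl reflection, so that $\zeta=0$
for $\B^+$. For each $c\in\CC$ it has a one-dimensional module $\CC_c$, in which
$\al\in\tg$ acts by $-c$ and $s_{11}(-u)\,s_{11}(u)^{-1}$ acts by
$\be_{c+d/2}/\be_{d/2}$.

Applying $\Delta$ and then the representation $\CC_c$ in the second factor, we get an
isomorphism $\iota_c$ of $\B^+$ onto a twisted Yangian $\B^+_c\subset\Y(\sll_2)$. By
\eqref{hatJ}, $\iota_c$ adds the term $[y,\chi]$ to the generator \eqref{gen}, where
$\chi\in\CC\al$ is determined by $(\chi,\al)=-c$. The Weyl reflection takes $\B^+_c$ to
$\B^+_{-c}$.

For $\ag=\sll_2$ the automorphism $\sigma$ agrees with $T(u)\mapsto T(-u)^{-1}$ up to
a shift. Compose it with a shift so that $\pi\sigma h(u)=h(-u)^{-1}$, and let
$\B^{\rm dg}\cong\Y(\sll_2)$ be the resulting algebra \eqref{diag}.

Now attach a twisted Yangian $\B^\circ_I\subset\Y(\s)$ to each orbit $I=\{i,i^*\}$ by
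\[
\B^\circ_I=\begin{cases}
\B^-&\text{if $i$ is compact},\\
\B^{\rm dg}&\text{if $i$ is complex},\\
\B^+_{c_i^\circ},\quad c_i^\circ=-(\eta,\al_i)/2,&\text{if $i$ is noncompact}.
\end{cases}
\]
In the complex case the two copies of $\sll_2$ are identified by $\theta$.

\begin{prop}\label{prop:levi}
For each orbit $I$ there is $s_I\in\CC$ such that
\[
\tau_{s_I}(\B^\circ_I)\subset\B_I\subset\tau_{s_I}(\B^\circ_I)\ot\Z_I.
\]
\end{prop}

\begin{proof}
We begin with the first inclusion. The Lie algebra $\s[x]^\theta$ is generated by its
components of degrees $0$ and $1$ if $i$ is complex or noncompact, and of degrees $0$
and $2$ if $i$ is compact. So $\B^\circ_I$ is generated by $\s\cap\kg$ and by lifts of
one more component.

If $i$ is complex, then the map $E$ of Lemma~\ref{lem:rigid} for $\B_I$ commutes with
$\s\cap\kg\cong\sll_2$, and so is a scalar. The same is true for $\B^{\rm dg}$. A shift
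makes the two scalars equal.

Let $i$ be noncompact and $y\in\s\cap\pg$. The difference $\pi_IJ(y)-J_I(y)$ is a
primitive element of $\U(\lv)$ depending equivariantly on $y\in\s$, so it is a fixed
multiple of $y$. All positive roots of $\kg$ have positive $\varpi_I$-degree, whence
$\pi_I(C_\kg)=C_\tg+2\rho_\kg$. Therefore $\pi_I$ takes the element \eqref{gen} to
\[
\widehat J_I(y)+s'y+\hf\,[y,\eta]
\]
for a constant $s'$. Up to a shift, these are the generators of $\B^+_{c_i^\circ}$.

Let $i$ be compact. For $y\in\s$ choose lifts $G(y)\in\B_I$ and $G'(y)\in\B^-$ of
$yx^2$, linear in $y$. Since $F_1\B^-=\U(\s)\subset\B_I$, we have $G'(y)\in N$. Hence
$y\mapsto G'(y)-G(y)$ defines an $\s$-module homomorphism $\s\to F_1N/F_1\B_I$. By
Lemma~\ref{lem:rigid}, the target has a filtration whose factors embed into
$(\lv\cap\kg)x$ and $\lv\cap\pg$. It therefore contains the adjoint module at most
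once, and one copy is given by $J_I(\s)\subset N$. So $G'(y)+2s_IJ_I(y)\in\B_I$ for
some $s_I$. By (Y3) this element is congruent to $\tau_{s_I}G'(y)$ modulo $\U(\s)$.

For the second inclusion we may assume that $s_I=0$. Put $C'=\B^\circ_I\ot\Z_I$ and
suppose that $\B_I\not\subset C'$. Let $\delta$ be the largest integer such that
$F_r\B_I\subset C'+F_{r-\delta}\Y_I$ for all $r$. Then $\delta\geqslant1$, since
$\gr\B_I\subset\gr C'$. The algebra $\B_I$ has a basis of ordered monomials in elements
of $\B_I^\circ$ and lifts of $\z[x]^\theta$. By the maximality of $\delta$, one of these
lifts, say $b\in F_r\B_I$, has the form $b=b'+b''$ with $b'\in C'$, where $b''$ has
degree $r-\delta$ and its symbol $v$ does not lie in $\gr C'$.

Let $y\in F_m\B^\circ_I$. As the symbol of $b$ is central, $[b,y]\in F_{r+m-1}\B_I$.
Thus $[b'',y]$ lies in $C'+F_{r-\delta+m-1}\Y_I$, and so
\begin{equation}\label{norm}
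[v,\s[x]^\theta]\subset\gr C'=\U(\s[x]^\theta)\ot\Sr(\z[x]).
\end{equation}
Identify $\U(\lv[x])$ with $\Sr(\lv[x])$ by symmetrization. The action of
$\s[x]^\theta$ preserves the degree in the $\theta$-odd variables of $\s[x]$. Let $v'$
be the part of $v$ of positive degree in these variables. It is nonzero, and by
\eqref{norm} it is invariant under $\s[x]^\theta$. Let $y_a$ be a basis of $\s$. Apply
$yx^R\in\s[x]^\theta$ to $v'$, where $R$ exceeds all exponents of $x$ in $v'$. The
variables of degree $\geqslant R$ do not occur in $v'$, and so
\[
\sum_a[y,y_a]\ot\frac{\partial v'}{\partial(y_ax^m)}=0\qquad\text{for all }m.
\]
Using both parities of $R$, we obtain this for all $y\in\s$. Since $\s$ has no center,
all these derivatives vanish. This contradicts the choice of $v'$.
\end{proof}

\subsection{The Harish-Chandra image}

Put $A=\B_\varnothing\subset\Y^0$ and
\[
\psi_j(u)=h_j(u)/h_{j^*}(-u),\qquad\text{so that}\quad\psi_j(u)\,\psi_{j^*}(-u)=1.
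\]
The symbols of the coefficients of the $\log\psi_j(u)$ span $\h[x]^\theta$. By
Section~\ref{subsec:low}, the image $A_I=\pi(\B^\circ_I)$ contains the coefficients of
the $\psi_i(u)$ with $i\in I$. By \eqref{grBI} it is generated by them.

\begin{prop}\label{prop:hc}
The numbers $s_I$ coincide for all orbits $I$. If they are zero, then $A$ is generated
by the coefficients of the $\psi_j(u)$. Its characters then correspond bijectively to
the tuples of series in $1+u^{-1}\CC[[u^{-1}]]$ which satisfy
$\psi_j(u)\,\psi_{j^*}(-u)=1$.
\end{prop}

\begin{proof}
Let $I$ and $I'=\{j,j^*\}$ be adjacent orbits. After a shift we may take $s_I=0$; put
$s=s_{I'}$. By Proposition~\ref{prop:levi}, the coefficients of $h_j(u-s)/h_{j^*}(-u-s)$
belong to $A$, and $A\subset A_I\ot\Z_I$. Consider the character of $\Y^0$ which takes all
series $z_k(u)$ in \eqref{gz} to $1$ and takes $g_i(u)$, $i\in I$, to $1+u^{-2}$. On
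$A_I\ot\Z_I$ it agrees with the counit. It takes $h_j(u)$ and $h_{j^*}(u)$ to the same
nonconstant even rational function $f(u)$. Hence $f(u-s)=f(u+s)$, which forces $s=0$.
The first claim follows because the diagram of orbits is connected. The others follow
from $\gr A=\Sr(\h[x]^\theta)$.
\end{proof}

Replacing $\B$ by its image under a shift, {\it we assume from now on that all $s_I$
are zero}.

\section{Representations of the twisted Yangians}\label{sec:rep}

\subsection{Highest weight representations}

Take the grading defined by $\varpi_\varnothing$. A $\B$-module is a {\it highest weight
module\/} if it is generated by a nonzero vector $\xi$ such that $\B^{[m]}\xi=0$ for
$m>0$, and each $b\in\B^{[0]}$ acts on $\xi$ by $\chi(\pi(b))$, where $\chi$ is a
character of $A$. We record $\chi$ by the {\it highest weight\/}
$\vp=(\vp_1(u),\dots,\vp_n(u))$, where
\begin{equation}\label{phi}
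\vp_j=\be_{\nu_j}\,\chi(\psi_j),\qquad
\nu_j=\begin{cases}(\rho-\eta,\al_j)/2&\text{if }j=j^*,\\0&\text{if }j\ne j^*.\end{cases}
\end{equation}
By \eqref{eta}, $\nu_j=0$ for compact $j$, while $\nu_j=c_j^\circ+d_j/2$ for
noncompact $j$. The highest weights are the tuples of series with constant term $1$
such that $\vp_j(u)\,\vp_{j^*}(-u)=1$.

By (Y4), the tensor product of the highest vector of $L(\la)$ with a highest vector of
weight $\vp$ is a highest vector of the weight
\begin{equation}\label{tens}
\vp_j(u)\,\la_j(u)/\la_{j^*}(-u),\qquad j=1,\dots,n.
\end{equation}

\begin{prop}\label{prop:hw}
For each highest weight $\vp$ there is a unique irreducible highest weight module
$V(\vp)$. It is a subquotient of a module $L(\la)$, and it has finite-dimensional
$\tg$-weight spaces if all $\vp_j$ are rational. Every finite-dimensional irreducible
$\B$-module is isomorphic to $V(\vp)$ for a unique $\vp$.
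\end{prop}

\begin{proof}
In a highest weight module, $\CC\xi$ is the top eigenspace of $\varpi_\varnothing$. So
the universal module of highest weight $\vp$ has at most one irreducible quotient, and
an irreducible module determines its highest weight. For $\la_j=\chi(\psi_j)^{1/2}$ the
highest vector of $L(\la)$ generates a $\B$-module of highest weight $\vp$.

If the $\vp_j$ are rational, then $\la$ can be chosen rational, and (Y5) applies. Indeed,
for a complex orbit take $\la_j=\chi(\psi_j)$ and $\la_{j^*}=1$. For $j=j^*$ write
$\chi(\psi_j)=\prod_a\be_a$ and take $\la_j=\prod_a(1-au^{-1})$.

In a finite-dimensional module, take an eigenspace of $\varpi_\varnothing$ whose
eigenvalue has the largest real part. By \eqref{grBI}, the algebra $\B^{[0]}$ acts on it
through the commutative algebra $A$. A common eigenvector is a highest vector.
\end{proof}

\begin{defin}
A highest weight $\vp$ is {\it admissible at the node\/} $j$ if there is a monic
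polynomial $P_j$, required to be even when $j=j^*$, such that
\begin{alignat}{2}
\vp_j&=D_{d_j}(P_j)\qquad&&\text{for compact or complex $j$},\label{adm1}\\
\vp_j&=\be_{c+d_j/2}\,D_{d_j}(P_j)\quad\text{with some }c\in\CC
\qquad&&\text{for noncompact $j$}.\label{adm2}
\end{alignat}
\end{defin}

If $P_j(c)=0$ in \eqref{adm2}, then by \eqref{step} we may replace the pair $(c,P_j)$ by
$(c-d_j,\,P_j/(u^2-c^2))$. Repeating this, we arrive at a {\it reduced\/} pair, one with
$P_j(c)\ne0$. It is unique. Indeed, the coefficient of $u^{-1}$ shows that two values of
$c$ differ by a multiple of $d_j$, and by \eqref{step} the polynomial paired with the
larger value vanishes at that value. We call the $P_j$ the {\it Drinfeld polynomials\/} and $c$
the {\it parameter\/} of the node, always taking the reduced pair. Note that
$P_{j^*}(u)=\pm P_j(-u)$.

\subsection{Low rank representations and reflections}

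We rely on the following theorem of Molev \cite{m98}, \cite[Sections~4.3 and~4.4]{mbook}.
{\it Every finite-dimensional irreducible $\B^-$-module is the restriction of a
finite-dimensional irreducible $\Y(\sll_2)$-module $L$. Every finite-dimensional
irreducible $\B^+$-module has the form $L\ot\CC_c$ with such an $L$.}

For $V=V(\vp)$ and an orbit $I$, let $V^I$ be the eigenspace of $\varpi_I$ which contains
the highest vector.

\begin{prop}\label{prop:rankone}
The space $V^I$ is an irreducible $\B_I^\circ$-module. The action of $\B_I$ on it is the
restriction of an action of $\B^\circ_I\ot\Z_I$ in which $\Z_I$ acts by scalars. The space
$V^I$ is finite-dimensional if and only if $\vp$ is admissible at $i\in I$. If this holds
and $i$ is noncompact with parameter $c$, then the pullback of $V^I$ to $\B^+$ is
$L\ot\CC_c$, where $L$ has a highest weight $D_{d_i}(Q)$ with $Q(u)\,Q(-u)=\pm P_i(u)$.
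\end{prop}

\begin{proof}
Since $V$ is irreducible and $V^I$ is its top graded component, $V^I$ is irreducible over
$\B^{[0]}$, and hence over $\B_I$ by \eqref{grBI}. It is a subquotient of the top component
of some $L(\la)$. That component is a highest weight $\Y_I$-module, so $\Z_I$ acts on it by
scalars. The first two claims now follow from Proposition~\ref{prop:levi}.

If $i$ is complex, then $V^I$ is the irreducible $\Y(\sll_2)$-module of highest weight
$\vp_i$, and we apply (Y5). Let $i=i^*$ and $d=d_i$. For $\la=D_d(Q)$ we have
$\la(u)/\la(-u)=D_d(P)$ with $P(u)=\pm Q(u)\,Q(-u)$, and every even monic polynomial $P$
arises in this way. So in the compact case the criterion follows from Molev's theorem
and \eqref{tens}. In the noncompact case, the pullback of $V^I$ along $\iota_{c_i^\circ}$ is
the irreducible $\B^+$-module on which $\psi$ takes the value
$\chi(\psi_i)\,\be_{\nu_i}/\be_{d/2}=\vp_i/\be_{d/2}$. The criterion follows in the same way.

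Finally, an isomorphism $V^I\cong L\ot\CC_c$ gives a pair $(c,P)$ satisfying \eqref{adm2},
and $V^I$ has $\deg Q+1$ distinct weights. If the pair were not reduced, then $V^I$ would be
a subquotient of a module $L'\ot\CC_{c-d}$ having only $\deg Q$ distinct weights, which is impossible.
\end{proof}

Let $i$ be a noncompact node and $w_i$ the simple reflection. Let $\dot w_i$ be the standard
lift of $w_i$ to an inner automorphism of $\g$, extended to $\Y$. Then $\B'=\dot w_i(\B)$ is
a twisted Yangian for $\theta'=\dot w_i\theta\dot w_i^{-1}$. The involution $\theta'$ agrees
with $\theta$ on $\h$, and so preserves the triangular decomposition. The node $i$ stays
noncompact. A node $j=j^*\ne i$ changes from compact to noncompact, or conversely, exactly
when $m_{ij}$ is odd. The reflection $w_i$ takes the positive roots of $\kg$ to those of
$\kg'=\dot w_i\kg$, and therefore $\eta'=w_i\eta$.

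For $I=\{i\}$ the automorphism $\dot w_i$ commutes with $\pi_I$, fixes $\Z_I$ pointwise, and
takes $\B^+_{c_i^\circ}$ to $\B^+_{-c_i^\circ}$. In particular, the shifts of $\B'$ are again
zero. Given a $\B$-module $V$, let $V'$ be the $\B'$-module obtained through $\dot w_i^{-1}$.

\begin{prop}\label{prop:refl}
Suppose that $\vp$ is admissible at the noncompact node $i$, with parameter $c$. Then
$V(\vp)'\cong V(\vp')$, where
\begin{equation}\label{refl}
\vp'_i=\be_{-c+d_i/2}\,D_{d_i}(P_i),\qquad
\vp'_j=\vp_j\prod_{t\in T_{ij}}\be_{c+t}\quad\text{for }j\ne i.
\end{equation}
\end{prop}

\begin{proof}
Put $V=V(\vp)$, $I=\{i\}$, $d=d_i$ and $c^\circ=c_i^\circ$. The space $V^I$ is also the top
$\varpi_I$-eigenspace of $V'$. As such, its pullback to $\B^+$ is the twist of $L\ot\CC_c$ by the
Weyl reflection, which is $L\ot\CC_{-c}$. Let $\xi'$ be the highest vector of this module. A lift
of a weight vector of $\n_+[x]^{\theta'}$ has either weight $\al_i$ or positive $\varpi_I$-degree,
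and so it kills $\xi'$. Since $\xi'$ spans a weight space, it is a highest vector of $V'$, and
$\vp'_i$ is as stated.

Let $\chi$ and $\chi'$ be the characters of $A_I\ot\Z_I$ defined by $\xi$ and $\xi'$. They agree on
$\Z_I$. Put $G(u)=g_i(u)/g_i(-u)$. By \eqref{gz},
\[
\psi_i(u)^{-1}=G(u+d/2)\,G(u-d/2),\qquad
\psi_j(u)=\frac{z_j(u)}{z_{j^*}(-u)}\prod_{t\in T_{ij}}G(u+t).
\]
The first relation shows that the coefficients of $G$ lie in $A_I$. Since $\nu_i=d/2+c^\circ$ and
$\nu_i'=d/2-c^\circ$, we have
\[
\frac{\chi(\psi_i)}{\chi'(\psi_i)}=
\frac{\be_{c+d/2}\,\be_{c-d/2}}{\be_{c^\circ+d/2}\,\be_{c^\circ-d/2}}.
\]
For any finite set $T=-T$ we have $\prod_{t\in T}\be_c(u+t)=\prod_{t\in T}\be_{c+t}(u)$. It follows
that $\chi'(G)/\chi(G)=\be_c/\be_{c^\circ}$, and hence
\[
\frac{\chi'(\psi_j)}{\chi(\psi_j)}=\prod_{t\in T_{ij}}\frac{\be_{c+t}}{\be_{c^\circ+t}}.
\]
It remains to verify the identity
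\begin{equation}\label{triv}
\be_{\nu'_j}=\be_{\nu_j}\prod_{t\in T_{ij}}\be_{c^\circ+t}.
\end{equation}
Put $m=m_{ij}$, so that $(\eta',\al_j)=(\eta,\al_j)-2mc^\circ$. For $j=j^*$ this gives
$\nu_j'=\nu_j+mc^\circ$. The case $m=0$ is clear, so let $m>0$.

Suppose that $j$ is complex, or that it is compact for both $\theta$ and $\theta'$. Then
\eqref{eta} gives $(\eta,\al_j)=(\eta',\al_j)$. So $c^\circ=0$ and both sides of \eqref{triv} equal $1$.

If $m=1$ and $j=j^*$, then one of $\nu_j$ and $\nu_j'=\nu_j+c^\circ$ is zero, and \eqref{triv} follows.

If $m=2$ and $j$ is noncompact, then $\al_i+\al_j$ is a simple root of $\kg$ of squared length $2d$.
Hence $(\eta,\al_j)=d+2c^\circ$. As $d_j=2d$, we get $\nu_j=d/2-c^\circ$ and $\nu_j'=d/2+c^\circ$, which
gives \eqref{triv}.

If $m=3$, then we may assume that $j$ is compact for $\theta$, because \eqref{triv} is symmetric in
$\B$ and $\B'$. The simple roots of $\kg$ are $\al_j$ and $2\al_i+\al_j$. By \eqref{eta} we get
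$c^\circ=d/2$, and \eqref{triv} reads $\be_{3d/2}=\be_{3d/2}\,\be_{d/2}\,\be_{-d/2}$.
\end{proof}

We call the map $\vp\mapsto\vp'$ the {\it reflection at\/} $i$.

\subsection{Classification theorem}

After applying an automorphism of $\g$, we may assume that at most one node is noncompact
\cite[Chapter~VI]{k}. If $\kg$ has a center, then $\theta$ is inner and there is one noncompact node;
the corresponding simple root has coefficient $1$ in the highest root.

Suppose that $\kg$ is semisimple and one node is noncompact. Then $\kg$ has exactly one simple root
$\gamma$ besides the $\bar\al_j$ with $j$ compact or complex. Up to conjugacy, all such involutions are
obtained by taking the node $l$ of the following subdiagram as the noncompact node.

\begin{center}\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|l}
type&subdiagram&$\gamma$&pairs\\\hline
$C$&$C_l$, $l\geqslant2$&$-2\ve_l$&$(\spa_{2n},\spa_{2l-2}\oplus\spa_{2n-2l+2})$\\\hline
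$B$&$B_{l+1}$, $l\geqslant1$&$-\ve_l-\ve_{l+1}$&$(\oa_{2n+1},\oa_{2l-1}\oplus\oa_{2n-2l+2})$\\
&&&$l=1$: $(F_4,\oa_9)$;\quad$l=2$: $(F_4,\spa_6\oplus\sll_2)$\\\hline
$D$&$D_{l+1}$, $l\geqslant3$&$-\ve_l-\ve_{l+1}$&$(\oa_{2n},\oa_{2l-2}\oplus\oa_{2n-2l+2})$\\
&&&$l=3$: $(E_6,\sll_6\oplus\sll_2)$, $(E_7,\oa_{12}\oplus\sll_2)$,\\
&&&\phantom{$l=3$:} $(E_8,E_7\oplus\sll_2)$\\
&&&$l=4$: $(E_7,\sll_8)$, $(E_8,\oa_{16})$\\\hline
$D^*$&$D_l$, $l\geqslant3$, $1^*=2$&$-\ve_l$&$(\oa_{2n},\oa_{2l-3}\oplus\oa_{2n-2l+3})$\\
&&&$l=3$: $(\sll_{2k},\oa_{2k})$, $(E_6,\spa_8)$\\\hline
$G$&$G_2$, $l=2$&$3\al_1+2\al_2$&$(G_2,\sll_2\oplus\sll_2)$
\end{tabular}
\end{center}

The nodes of a classical subdiagram are numbered as in \cite{amr}. Thus $\al_j=\ve_{j-1}-\ve_j$ for
$j\geqslant2$, and $\al_1$ equals $-\ve_1$, $-2\ve_1$ or $-\ve_1-\ve_2$ in types $B$, $C$ or $D$. We scale
the form so that the $\ve_j$ are orthonormal. In type $G$ we take $d_1=1$ and $d_2=3$. For $E_7$ and $E_8$
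with $l=4$, the nodes $4$ and $5$ lie on the longest arm of the diagram. The column $\gamma$ is verified in
the proof below, and the last column is read off from the simple roots of $\kg$. Together with the pairs
having no noncompact node and those where $\kg$ has a center, these exhaust Cartan's list, apart from
$(\sll_{2n+1},\oa_{2n+1})$.

For an even polynomial $P$ and $a\in\CC$, define the {\it descent\/} $a\dn P=a-r$, where $r\geqslant0$ is the
largest integer such that
\[
\prod_{k=0}^{r-1}\big(u^2-(a-k)^2\big)\quad\text{divides}\quad P(u).
\]
Let $\vp$ be admissible at all nodes, with Drinfeld polynomials $P_j$ and parameter $c$ at the node $l$. Put
\begin{equation}\label{aj}
a_l=c,\qquad a_j=(a_{j+1}-\hf)\dn P_j,
\end{equation}
where $j$ decreases from $l-1$ to $2$ in types $B$ and $C$, to $3$ in types $D$ and $D^*$, and to $1$ in type $G$.

In types $B$ and $D$ we need a second sequence, which starts at the index $j_0=1$ or $j_0=2$, respectively.
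\begin{itemize}
\item In type $D$, let $a_2$ be the larger and $b_2$ the smaller of the numbers $(a_3-\hf)\dn P_1$ and
$(a_3-\hf)\dn P_2$. (Their difference is an integer.)
\item In type $B$ with $l\geqslant2$, let $r$ be the largest integer such that
$\prod_{k=0}^{r-1}\big(u^2-(a_2-\frac14-\frac k2)^2\big)$ divides $P_1(u)$. Put
$a_1=a_2-\hf-\lfloor r/2\rfloor$ and $b_1=a_2-\lceil r/2\rceil$.
\item In type $B$ with $l=1$, put $a_1=c-\frac14$ and $b_1=c+\frac14$ instead of using \eqref{aj}.
\end{itemize}
Then set
\begin{equation}\label{bj}
b_j=(b_{j-1}-\hf)\dn P_j,\qquad j=j_0+1,\dots,l+1.
\end{equation}

\begin{thm}\label{thm:main}
Every finite-dimensional irreducible $\B$-module is isomorphic to $V(\vp)$ for a unique highest weight
$\vp$, and $\vp$ is admissible at all nodes. Conversely, let $\vp$ be admissible at all nodes. If there is no
noncompact node, or if $\kg$ has a center, then $V(\vp)$ is finite-dimensional. In the remaining cases,
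$V(\vp)$ is finite-dimensional if and only if the following condition holds.

\smallskip\noindent
Type $C$: \ $a_2\in\ZZ$, and $P_1(r-\hf)=0$ for all integers $r$ with $1\leqslant r\leqslant a_2$.

\smallskip\noindent
Types $B$ and $D$: \ $a_{j-1}+b_j+\hf$ is a nonpositive integer for some $j$ with $j_0<j\leqslant l+1$.

\smallskip\noindent
Type $D^*$: \ $2a_3\in\ZZ$, and $P_2(a_3+\hf-r)=0$ for all integers $r$ with $1\leqslant r\leqslant2a_3$.

\smallskip\noindent
Type $G$: \ $\be_{3/2-c}\,\be_{a_1-1}\,\be_{a_1}\,\be_{a_1+1}\,D_3(P_2)=D_3(R)$ for an even monic polynomial $R$.
\end{thm}

\begin{proof}
The first statement follows from Propositions~\ref{prop:hw} and~\ref{prop:rankone}. Let $\vp$ be admissible
at all nodes and put $V=V(\vp)$.

Suppose first that $\kg$ has a center, and let $i$ be the noncompact node. Let $M(c)$ be the irreducible module
whose highest weight has the $i$-th component $\be_{c+d_i/2}$ and all other components equal to $1$. By
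Proposition~\ref{prop:rankone}, all spaces $M(c)^{\{j\}}$ are one-dimensional. So every element of $\B$ of weight
$-\al_j$ kills the highest vector. No root contains $\al_i$ more than once, and therefore the Lie algebra
$\n_-[x]^\theta$ is generated by its components of weights $-\al_j$. Hence it has a basis whose lifts kill the
highest vector, and $\dim M(c)=1$. Write $P_j(u)=\pm Q_j(u)\,Q_j(-u)$ and put $\la_j=D_{d_j}(Q_j)$. By
\eqref{tens}, $V$ is a subquotient of the finite-dimensional module $L(\la)\ot M(c)$.

From now on $\kg$ is semisimple.

\begin{lem}\label{lem:nilp}
Suppose that for each simple root $\delta$ of $\kg$, some power of the root vector $f_\delta\in\kg$ of weight
$-\delta$ kills a nonzero vector of $V$. Then $\dim V<\infty$.
\end{lem}

\begin{proof}
The operator ${\rm ad}\,f_\delta$ is locally nilpotent on $\Y$. So the vectors killed by powers of $f_\delta$ form
a submodule, which must be all of $V$. The root vector $e_\delta$ is also locally nilpotent on $V$. Hence the set
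of weights of $V$ is stable under the Weyl group of $\kg$. A dominant weight is a nonnegative combination of the
simple roots of $\kg$, and so it pairs nonnegatively with $\varpi_\varnothing$. Each weight of $V$ is obtained from
the top one by subtracting elements $\bar\al_j$, and each subtraction lowers this pairing by $1$. Thus $V$ has
finitely many dominant weights, and hence finitely many weights. The weight spaces are finite-dimensional by
Proposition~\ref{prop:hw}.
\end{proof}

By Proposition~\ref{prop:rankone}, the hypothesis of the lemma holds for $\delta=\bar\al_j$ whenever $j$ is compact
or complex. This proves the theorem when there is no noncompact node.

In the other cases only $\delta=\gamma$ remains. Consider the following sequence $i_1,\dots,i_m$ of nodes and
final node $j$:
\[
\begin{array}{c|l|c}
\text{type}&i_1,\dots,i_m&j\\\hline
C&l,\,l-1,\dots,2&1\\
B&l,\,l-1,\dots,2,\,1,\,2,\dots,l&l+1\\
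D&l,\,l-1,\dots,3,\,2,\,1,\,3,\dots,l&l+1\\
D^*&l,\,l-1,\dots,3&2\\
G&2,\,1&2
\end{array}
\]
The rule stated before Proposition~\ref{prop:refl} shows that each $i_r$ is noncompact when its turn comes, and that
$j$ is compact or complex at the end. So the projection of $w_{i_1}\cdots w_{i_m}\al_j$ to $\tg$ is a simple root of
$\kg$. It has height greater than one, so it is $\gamma$, and it has the value listed in the first table.

We shall see that the highest weight is admissible at each $i_r$ when its turn comes. Granting this,
Proposition~\ref{prop:refl} identifies $V$ with an irreducible module $V(\widetilde\vp)$ over a conjugate of $\B$. If
$\dim V<\infty$, then $\widetilde\vp$ is admissible at $j$. Conversely, if $\widetilde\vp$ is admissible at $j$, then by
Proposition~\ref{prop:rankone} a power of $f_\gamma$ kills the new highest vector, and Lemma~\ref{lem:nilp} applies. So it
remains to compute $\widetilde\vp_j$. We write $D$ for $D_1$, and $[a,b]$ for the product of the factors $u^2-w^2$ over
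$w=a,a-1,\dots,b$. This product is empty if $b=a+1$.

\smallskip
{\it The way down.} Consider a node $k<l$ in the range of \eqref{aj}. The reflection at $k+1$, with parameter $a_{k+1}$,
changes $\vp_k$ to
\begin{equation}\label{down}
\be_{a_{k+1}}\,D(P_k)=\be_{a_k+1/2}\,D(P_k^-),\qquad P_k^-=P_k/[a_{k+1}-\hf,\,a_k+1].
\end{equation}
The pair $(a_k,P_k^-)$ is reduced. So the reflection at $k$ is defined and has parameter $a_k$. We also put $P_l^-=P_l$.
In type $G$, formula \eqref{refl} now gives the stated condition at once.

\smallskip
{\it Type $C$.} Put $a=a_2$. We have $\widetilde\vp_1=\be_{a+1/2}\,\be_{a-1/2}\,D_2(P_1)$. If this is admissible, then the
coefficient of $u^{-1}$ shows that $a\in\ZZ$. For an integer $a\geqslant0$, \eqref{step} gives
\[
\be_{a+1/2}\,\be_{a-1/2}=D_2\big([a-\hf,\hf]\big)^{-1},
\]
so admissibility means that $[a-\hf,\hf]$ divides $P_1$. Changing the sign of $a$ inverts the left hand side. Hence there is
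no condition for $a<0$.

\smallskip
{\it Type $D^*$.} Put $a=a_3$. We have $\widetilde\vp_2=\be_a\,D(P_2)$, and admissibility forces $2a\in\ZZ$. For $a\geqslant0$ we
have $\be_a=D(R)^{-1}$ with $R=\prod_{r=1}^{2a}(u-a-\hf+r)$, so admissibility means that $R$ divides $P_2$. Again there is no
condition for $a<0$.

\smallskip
{\it Types $B$ and $D$.} In type $D$, the reflections at the nodes $2$ and $1$ are defined, as in \eqref{down}. Their parameters
are $a_2$ and $b_2$ in some order, so they multiply $\vp_3$ by $\be_{a_2}\be_{b_2}$. In type $B$, the node $1$ has the parameter
$c_1=a_2-\frac14-\frac r2$ if $l\geqslant2$, and $c_1=c$ if $l=1$. The reflection at this node multiplies $\vp_2$ by
$\be_{c_1+1/4}\,\be_{c_1-1/4}=\be_{a_1}\be_{b_1}$. In both types $a_k-\hf-a_{k-1}$ is a nonnegative integer for $j_0<k\leqslant l$.

Put $b^*_{j_0}=b_{j_0}$. For $j_0<k\leqslant l$, let $b^*_k$ denote the parameter of the second reflection at $k$. By induction and
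\eqref{step}, just before this reflection the $k$-th component of the highest weight is
\[
\be_{1/2-a_k}\,\be_{a_{k-1}}\,\be_{b^*_{k-1}}\,D(P_k^-)=\be_{b^*_{k-1}}\,D(P_k^-R_k),\qquad R_k=[a_k-1,\,a_{k-1}+\hf].
\]
So the reflection is defined, and $b_k^*=(b^*_{k-1}-\hf)\dn(P_k^-R_k)$. At the end we obtain
\[
\widetilde\vp_{l+1}=\be_{a_l}\,\be_{b^*_l}\,D(P_{l+1}).
\]
Admissibility forces $a_l+b_l^*\in\ZZ$. By \eqref{step} it is automatic if this integer is nonpositive. Otherwise it means that
$[b_l^*-\hf,\,\hf-a_l]$ divides $P_{l+1}$. Thus $\dim V<\infty$ if and only if
\begin{equation}\label{crit}
a_l+\big((b^*_l-\hf)\dn P_{l+1}\big)+\hf\quad\text{is a nonpositive integer}.
\end{equation}

It remains to pass from the $b_k^*$ to the $b_k$. The number in \eqref{crit} and all the numbers $a_{k-1}+b_k+\hf$ are congruent to
$a_{j_0}+b_{j_0}$ modulo $\ZZ$. We may therefore assume that they are integers. Then all $a_k$, $b_k$ and $b_k^*$ are real. Moreover,
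$b_k\leqslant a_k+\hf$ for $j_0\leqslant k\leqslant l$, since this holds for $k=j_0$, the $a_k$ increase and the $b_k$ decrease. Call
an index $k$ {\it good\/} if $a_{k-1}+b_k+\hf\leqslant0$.

\begin{lem}\label{lem:good}
Let $j_0\leqslant k\leqslant l$. If one of the indices $j_0+1,\dots,k$ is good, then $a_k+b^*_k\leqslant0$. Otherwise $b_k^*=b_k$.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=j_0$ being trivial. Put $a=a_{k-1}$ and $b=b^*_{k-1}$.

Suppose that $a+b\leqslant0$. Since the factors are even in $w$, the descent from $b-\hf$ can use the factors of $R_k$ for all
$w\geqslant1-a_k$. This gives $b_k^*\leqslant-a_k$. Also, either an earlier index is good, or $b=b_{k-1}$ and then $k$ is good.

Now suppose that $a+b>0$. By induction no earlier index is good and $b=b_{k-1}$. All numbers $w=b-\hf,\dots,\hf-a$ satisfy
$|w|<a+\hf$. On the other hand, the factors $u^2-w^2$ of $P_k/P_k^-$ and of $R_k$ have $w\geqslant a+\hf$. So the polynomials $P_k$,
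$P_k^-$ and $P_k^-R_k$ have the same multiplicities at the zeros of $[b-\hf,\hf-a]$. If this product does not divide $P_k$, then the two
descents stop at the same place. In that case $b_k^*=b_k$ and $k$ is not good. If it divides $P_k$, then $k$ is good and the product divides
$P_k^-$. The descent for $P_k^-R_k$ then continues through $w=-a-\hf,\dots,1-a_k$ by means of $R_k$, so that $b_k^*\leqslant-a_k$.
\end{proof}

If some index $k\leqslant l$ is good, then $a_l+b_l^*\leqslant0$ and \eqref{crit} holds. If none is, then $b_l^*=b_l$, and \eqref{crit} says
that $l+1$ is good. This completes the proof of the theorem.
\end{proof}

\begin{cor}\label{cor:param}
The finite-dimensional irreducible $\B$-modules are parameterized by the following data, subject to the condition of Theorem~\ref{thm:main}
in types $B$, $C$, $D$, $D^*$ and $G$: one monic polynomial for each complex orbit $\{j,j^*\}$, an even monic polynomial $P_j$ for each node
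$j=j^*$, and, if there is a noncompact node $i$, a number $c$ with $P_i(c)\ne0$.\qed
\end{cor}

For the pair $(\ag\oplus\ag,\ag)$ all nodes are complex and the algebra \eqref{diag} is $\Y(\ag)$. The corollary then becomes Drinfeld's
parameterization, which in types $B$, $C$, $D$ is \cite[Corollary~5.19]{amr}. In this case the argument uses the finite-dimensionality criterion
of (Y5) only for $\sll_2$. The corollary also describes the representations of the extended twisted Yangians of \cite{gr}, since each of these is
the tensor product of a twisted Yangian and a central polynomial algebra.

\begin{remark}
Take the pair $(\oa_{p+q},\oa_p\oplus\oa_q)$ of type $B$ or $D$ in the table, and let all $P_j$ be $1$. Then all the numbers $a_{j-1}+b_j+\hf$ equal
$2(c-c_l^\circ)$. So $V(\vp)$ is finite-dimensional exactly when $2(c_l^\circ-c)$ is a nonnegative integer. The $\tg$-weight of its highest vector is this
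integer times the spinor weight $-\hf(\ve_l+\dots+\ve_n)$ of $\oa_q$. The finite-dimensionality of the first nontrivial module in this family is one of
the difficulties singled out in the introduction of \cite{grw2}.
\end{remark}

\begin{remark}\label{rem:odd}
For the excluded pair $(\sll_{2n+1},\oa_{2n+1})$, the algebra $\kg$ is semisimple. By \eqref{gen}, whose proof does not use the assumption on complex nodes,
any two twisted Yangians differ by a shift. So $\B$ is a shift of Olshanski's special twisted Yangian, whose finite-dimensional irreducible representations
are classified in \cite{m98}. Together with Theorem~\ref{thm:main}, this accounts for every involution of every simple Lie algebra.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{amr} D. Arnaudon, A. Molev and E. Ragoucy, {\it On the $R$-matrix realization of Yangians and their representations},
Ann. Henri Poincar\'e {\bf 7} (2006), 1269--1325.

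\bibitem{br} S. Belliard and V. Regelskis, {\it Drinfeld J presentation of twisted Yangians}, SIGMA {\bf 13} (2017), 011.

\bibitem{bfm} Y. Billig, V. Futorny and A. Molev, {\it Verma modules for Yangians}, Lett. Math. Phys. {\bf 78} (2006), 1--16.

\bibitem{cp} V. Chari and A. Pressley, {\it A guide to quantum groups}, Cambridge University Press, 1994.

\bibitem{d} V. G. Drinfeld, {\it A new realization of Yangians and quantized affine algebras}, Soviet Math. Dokl. {\bf 36} (1988), 212--216.

\bibitem{gklo} A. Gerasimov, S. Kharchev, D. Lebedev and S. Oblezin, {\it On a class of representations of the Yangian and moduli space of monopoles},
Comm. Math. Phys. {\bf 260} (2005), 511--525.

\bibitem{gnw} N. Guay, H. Nakajima and C. Wendlandt, {\it Coproduct for Yangians of affine Kac--Moody algebras}, Adv. Math. {\bf 338} (2018), 865--911.

\bibitem{gr} N. Guay and V. Regelskis, {\it Twisted Yangians for symmetric pairs of types B, C, D}, Math. Z. {\bf 284} (2016), 131--166.

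\bibitem{grw1} N. Guay, V. Regelskis and C. Wendlandt, {\it Representations of twisted Yangians of types B, C, D: I}, Selecta Math. {\bf 23} (2017), 2071--2156.

\bibitem{grw2} N. Guay, V. Regelskis and C. Wendlandt, {\it Representations of twisted Yangians of types B, C, D: II}, Transform. Groups {\bf 24} (2019), 1015--1066.

\bibitem{grw0} N. Guay, V. Regelskis and C. Wendlandt, {\it Equivalences between three presentations of orthogonal and symplectic Yangians},
Lett. Math. Phys. {\bf 109} (2019), 327--379.

\bibitem{hl} B. Huang and K. Lu, {\it Finite-dimensional irreducible representations of the super Yangians of types B and D}, arXiv:2612.03857.

\bibitem{jlm} N. Jing, M. Liu and A. Molev, {\it Isomorphism between the $R$-matrix and Drinfeld presentations of Yangian in types $B$, $C$ and $D$},
Comm. Math. Phys. {\bf 361} (2018), 827--872.

\bibitem{k} A. W. Knapp, {\it Lie groups beyond an introduction}, 2nd edition, Birkh\"auser, 2002.

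\bibitem{lev} S. Z. Levendorskii, {\it On PBW bases for Yangians}, Lett. Math. Phys. {\bf 27} (1993), 37--42.

\bibitem{lu22} K. Lu, {\it A note on odd reflections of super Yangian and Bethe ansatz}, arXiv:2111.10655.

\bibitem{lu} K. Lu, {\it Classification of twisted Yangians as coideal subalgebras of Yangians}, arXiv:2610.25003.

\bibitem{mac} N. J. MacKay, {\it Rational $K$-matrices and representations of twisted Yangians}, J. Phys. A {\bf 35} (2002), 7865--7876.

\bibitem{m98} A. Molev, {\it Finite-dimensional irreducible representations of twisted Yangians}, J. Math. Phys. {\bf 39} (1998), 5559--5600.

\bibitem{mbook} A. Molev, {\it Yangians and classical Lie algebras}, Mathematical Surveys and Monographs 143, AMS, 2007.

\bibitem{m22} A. Molev, {\it Odd reflections in the Yangian associated with $\gl(m|n)$}, arXiv:2109.09462.

\bibitem{mr} A. Molev and E. Ragoucy, {\it Representations of reflection algebras}, Rev. Math. Phys. {\bf 14} (2002), 317--342.

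\bibitem{mr24} A. Molev and E. Ragoucy, {\it Representations of the super-Yangian of type $B(n,m)$}, arXiv:2311.12479.

\bibitem{o} G. Olshanski, {\it Twisted Yangians and infinite-dimensional classical Lie algebras}, in: Quantum Groups (Leningrad, 1990),
Lecture Notes in Math. 1510, Springer, 1992.

\bibitem{t} V. O. Tarasov, {\it Irreducible monodromy matrices for the $R$-matrix of the $XXZ$-model and lattice local quantum Hamiltonians},
Theor. Math. Phys. {\bf 63} (1985), 440--454.

\bibitem{w} C. Wendlandt, {\it Representations of twisted Yangians of types B, C and D}, PhD thesis, University of Alberta, 2019.

\end{thebibliography}

\end{document}
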